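# Split Kondo Peaks in the Biased Anderson Model: A Proof Valid down to Zero Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** The infinite-$U$ Anderson model with $N$ levels and two biased leads is treated in the Coulomb-blockade regime with rigorous error bounds. For weak tunneling, and uniformly down to zero temperature, the dot relaxes exponentially to a unique steady state. The rate $\gamma$ is of fourth order in the tunneling amplitude. The exact density of states has a logarithmic Kondo peak at each chemical potential, cut off by $\gamma$, with weight proportional to $N-1/N$. A weak magnetic field splits each peak but leaves an unshifted component. The proof rests on a dissipation inequality that holds for any number of lead excitations at once, so no class of diagrams is discarded.

## I. INTRODUCTION

A biased quantum dot has two Fermi surfaces at which a Kondo resonance can form, and it carries a current that tends to destroy both resonances. Wingreen and Meir [1], continuing work with Lee [2], studied this competition by solving the non-crossing approximation numerically. They found one peak in the density of states at each chemical potential, and attributed the suppression of the peaks to a lifetime that they estimated by the golden rule. Their approximation omits vertex corrections and produces a Kondo peak even for a noninteracting level. It therefore could not decide how the model itself behaves.

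The picture was later challenged by Coleman, Hooley and Parcollet [3], who argued that strong coupling survives at large bias. It has since been supported by an analysis of the non-crossing equations [4], by a resummation of self-energy and vertex diagrams for the Kondo model [5], and by flow equations [6], equations of motion [7] and quantum Monte Carlo [8]. Schoeller [9] showed that relaxation rates cut off the renormalization-group flow at every order. References [5] and [9] are the closest to the present work, and the leading logarithm and the rate found below agree with them. None of these calculations, however, bounds the sum of the omitted terms. At zero temperature those terms diverge precisely at the peaks.

Published mathematical results do not reach this regime. Resonance methods [10,11] need a temperature bounded below in terms of the coupling, and polymer expansions [12] need integrable reservoir correlations. Both also need relaxation at second order in the coupling. Here the correlations decay as $1/t$ and the second-order spin relaxation rate vanishes. Scattering methods require a weak interaction, and Ref. [13] lists the Coulomb-blockade regime as an open problem.

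In this paper we prove that the split peaks and their dissipative cutoff are properties of the exact model of Ref. [1]. To our knowledge this is the first such proof. With the level at energy zero, level width $\Gamma\to0$, a fixed bias and $T=0$, we obtain

$$
\rho(\omega)=\frac{\Gamma(\omega)}{2\pi\omega^2}
+\Big(N-\frac1N\Big)\sum_{\alpha=L,R}\frac{\Gamma(\mu_\alpha)\Gamma_\alpha(\mu_\alpha)}{2\pi^2\mu_\alpha^3}
\ln\frac1{|\omega-\mu_\alpha+i\gamma|}+\Gamma^2r(\omega)+o(\Gamma^2),
$$

where $r$ is bounded and has no structure on the scale $\gamma$.

Three ingredients are borrowed. The damped-mode representation of the leads is that of the hierarchical equations of motion [14]. The fact that Matsubara contractions decouple from the stationary mode comes from the real-time renormalization group [9,15]. The first transformation is of Schrieffer–Wolff type [16]. The new step is a second transformation, after which the full generator obeys a dissipation inequality with the sharp rate $\gamma$.

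Section II A formulates the problem, Sec. II B proves the inequality, and Sec. II C applies it to the Green function. The theorems are stated in Sec. II D and discussed in Sec. III. An appendix computes the low-order coefficients.

## II. THE BIASED ANDERSON MODEL

### A. General Formulation

#### 1. The Model

The dot has an empty state $|0\rangle$ and $N\ge2$ singly occupied states $|\sigma\rangle$. The operators $d_\sigma=|0\rangle\langle\sigma|$ anticommute with the lead fields. We write $n_0=|0\rangle\langle0|$ and $Y_{ab}=\{d_a,d_b^\dagger\}=\delta_{ab}n_0+d_b^\dagger d_a$. With spin sums implied,

$$
H=H_{\rm leads}+H_d+\lambda(\psi^\dagger d+d^\dagger\psi),\qquad
H_d=\sum_\sigma\epsilon_\sigma d_\sigma^\dagger d_\sigma,\qquad \lambda=\sqrt\Gamma. \tag{1}
$$

As in Ref. [1], the coupling is Lorentzian and centered on the level: $\Gamma(\epsilon)=\Gamma\Lambda(\epsilon)$, with $\Lambda=W^2/(\epsilon^2+W^2)$. Lead $\alpha$ contributes $\Gamma_\alpha(\epsilon)=p_\alpha\Gamma(\epsilon)$, where $p_\alpha>0$ and $p_L+p_R=1$. Let $f_\alpha$ be the Fermi functions and $f=p_Lf_L+p_Rf_R$. For the uncoupled leads,

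$$
\langle\psi_\sigma^\dagger(0)\psi_\sigma(t)\rangle=\int\frac{d\epsilon}{2\pi}\Lambda f\,e^{-i\epsilon t},\qquad
\langle\psi_\sigma(t)\psi_\sigma^\dagger(0)\rangle=\int\frac{d\epsilon}{2\pi}\Lambda(1-f)\,e^{-i\epsilon t}. \tag{2}
$$

The initial state is the product of this lead state with any dot state that commutes with $n_0$.

We set $\hbar=k_B=e=1$, $\mu_R=1$ and $\mu_L=1+V$. With $\ell=\ln(1/\Gamma)$, we assume throughout that $\Gamma$ is sufficiently small and

$$
0\le V\le\tfrac12,\qquad 0\le T\le\ell^{-2},\qquad
\theta\equiv V+T\ge\Gamma^{1/5},\qquad |\epsilon_\sigma|\le C_0\Gamma^2. \tag{3}
$$

Constants depend only on $N$, $W$, $p_\alpha$ and the arbitrary number $C_0$. The symbol $\tilde O$ allows a fixed power of $\ell$. A quantity is *negligible* if it is $O(\Gamma^k)$ for every $k$, as $e^{-1/4T}$ is. Define

$$
\gamma=\frac N{2\pi}\int_{1/2}^\infty d\epsilon\,\frac{\Gamma(\epsilon)^2}{\epsilon^2}f(\epsilon)[1-f(\epsilon)]. \tag{4}
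$$

Since $\int f_L(1-f_R)=V/(1-e^{-V/T})$, the ratio $\gamma/(\Gamma^2\theta)$ is bounded above and below. With $\kappa=\theta^{-1/2}$ we therefore have $\gamma^{-1/2}=O(\kappa/\lambda^2)$.

#### 2. The Damped-Mode Representation

For $t\ge0$, closing the contours turns the two functions (2) into $\sum_jv_j^2f_je^{-iz_jt}$ and $\sum_jv_j^2g_je^{-iz_jt}$. There is one band mode $j=0$ and there are Matsubara modes $j=(\alpha,\nu)$:

$$
\begin{aligned}
&z_0=-iW, && v_0^2=W/2, && f_0=1-g_0=f(-iW),\\
&z_j=\mu_\alpha-i\nu, && v_j=(1+\nu)^{-1}, && f_j=-g_j=ip_\alpha\Lambda(z_j)/v_j^2 .
\end{aligned} \tag{5}
$$

The Matsubara part of $\sum_j$ means $T\sum_\alpha\sum_\nu$ over $\nu=\pi T,3\pi T,\dots$. At $T=0$ it means $\sum_\alpha\int_0^\infty d\nu/2\pi$, and $f_0=1$. The weights $f_j,g_j$ are uniformly bounded. We put $\nu_j=-\operatorname{Im}z_j$.

Let $\mathcal H$ be the tensor product of the space of dot operators with the fermionic Fock space over these modes. Its vectors are square-summable combinations of dot operators multiplied by anticommuting symbols $c_{j\sigma},\bar c_{j\sigma}$, called *legs*. Legs anticommute with $d$ and $d^\dagger$. We abbreviate $c_\sigma=\sum_jv_jc_{j\sigma}$ and $\bar c_\sigma=\sum_jv_j\bar c_{j\sigma}$.

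The leg $c_j$ has frequency $z_j$ and the leg $\bar c_j$ has frequency $-\bar z_j$. The operator $L_0$ multiplies a monomial by the sum of its leg frequencies. The operator $L_1u=[u,\psi^\dagger d+d^\dagger\psi]$ is defined by Wick's rule. The new field either becomes a leg $c$ or $\bar c$, or is contracted with a leg of $u$ of the same spin:

$$
\langle c_j\psi^\dagger\rangle=v_jg_j,\quad \langle\psi^\dagger c_j\rangle=v_jf_j,\quad
\langle\psi\bar c_j\rangle=v_j\bar g_j,\quad \langle\bar c_j\psi\rangle=v_j\bar f_j. \tag{6}
$$

Thus $L_1$ is linear in the Fock operators $\mathsf a^*(\xi)$ and $\mathsf a(\xi)$ that create and remove legs. It is bounded, because $\|\mathsf a(\xi)\|=\|\xi\|$. Set

$$
L=L_0+\lambda L_1+\lambda^4L_4,\qquad \lambda^4L_4u=[u,H_d]. \tag{7}
$$

Linear functionals on $\mathcal H$ are written to the left of operators. Let $\varphi_{\rm in}$ equal the initial dot state on legless vectors and vanish on vectors with legs. Fix a spin $\sigma$ and let $Qu=[d_\sigma^\dagger,u\}$ be the graded commutator. For any dot operator $Z$ and $t,t'\ge0$,

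$$
\langle Z(t)\rangle=\varphi_{\rm in}e^{-itL}Z,\qquad
\langle\{d_\sigma(t'+t),d_\sigma^\dagger(t')\}\rangle=\varphi_{\rm in}e^{-it'L}Qe^{-itL}d_\sigma. \tag{8}
$$

These identities are exact. Both sides have convergent Dyson series in $\lambda$, since the perturbations are bounded. In each nested commutator, a field has evolved for a positive time before it is contracted with a newly introduced one. The two series therefore agree term by term, by Wick's theorem and (5).

Let $\mathcal I\subset\mathcal H$ be the closed subspace with dot factor $1$ and only Matsubara legs. Because $f_j=-g_j$ on those legs, the operators $L_1$, $L_4$ and $Q$ annihilate $\mathcal I$, while $L_0$ preserves it.

Two symmetries will be used. First, $L_0$ and $L_1$ commute with $U(N)$, which includes charge conservation. Second, $(Lu)^\dagger=-L(u^\dagger)$, where conjugation exchanges $c_j$ and $\bar c_j$.

#### 3. Regular Operators

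An operator is *regular* if it is a sum of boundedly many normally ordered monomials $\mathsf m\otimes\mathsf a^*(\xi_1)\cdots\mathsf a(\xi_n)$ of bounded degree. Here $\mathsf m$ is a uniformly bounded map of the dot factor and $|\xi_i(j)|\le v_j$. A vector or functional is regular if it has boundedly many legs and its kernels are bounded by $C\prod v_j$.

Regular operators are bounded, are closed under products, and preserve regular vectors and functionals. Comparison with integrals gives, uniformly in $T$,

$$
\sum_jv_j^2e^{-2\nu_jt}\le\frac C{1+t},\qquad
\sum_j\frac{v_j^2}{\nu_j+\gamma}\le C\ell,\qquad
\sum_{j,k}\frac{v_j^2v_k^2}{\nu_j+\nu_k}\le C,\qquad
\sum_{j,k}\frac{v_j^2v_k^2}{(\nu_j+\nu_k)(\nu_j+\nu_k+\gamma)}\le C\ell. \tag{9}
$$

### B. The Dissipation Inequality

Every leg frequency has modulus at least $\min(1,W)$. Divide the form factors of $L_1$ by their frequencies, with a minus sign for annihilators. This gives a regular operator $S_1$ with $[S_1,L_0]=-L_1$, and hence

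$$
e^{\lambda S_1}Le^{-\lambda S_1}=L_0+\lambda^2M_2+\lambda^3M_3+\lambda^4(M_4+L_4)+O(\lambda^5),\qquad
M_n=\frac{n-1}{n!}\operatorname{ad}_{S_1}^{\,n-1}L_1. \tag{10}
$$

The remainder is bounded in operator norm. Each $M_n$ is regular, and the degrees of its monomials have the parity of $n$.

Write $M_2=D_2+M^0+M^++M^-$. Here $D_2$ contains no Fock operator, $M^0$ contains one creator and one annihilator, $M^+$ two creators, and $M^-$ two annihilators. Let $S^\pm$ be obtained by dividing the kernel of $M^\pm$ by $\tilde z_1+\tilde z_2-i\gamma$, where $\tilde z_{1,2}$ are the two leg frequencies. The identity

$$
(\tilde z_1+\tilde z_2-i\gamma)^{-1}=i\int_0^\infty dt\,e^{-\gamma t}e^{-i\tilde z_1t}e^{-i\tilde z_2t}
$$

writes $S^\pm$ as an integral of monomials. By (9), their norms integrate to at most $C\int e^{-\gamma t}(1+t)^{-1}dt\le C\ell$.

The operator $S_2=S^+-S^-$ satisfies $[S_2,L_0]=-M^+-M^--i\gamma(S^++S^-)$. Put $\Omega=e^{\lambda^2S_2}e^{\lambda S_1}=1+O(\lambda)$. It preserves the domain of $L_0$, because both commutators with $L_0$ are bounded. Then

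$$
\begin{aligned}
\Omega L\Omega^{-1}={}&L_0+\lambda^2(D_2+M^0)+\lambda^3M_3\\
&+\lambda^4\Big(L_4+M_4+\big[S_2,\,D_2+M^0+\tfrac12M^++\tfrac12M^-\big]\Big)+\tilde O(\lambda^5).
\end{aligned} \tag{11}
$$

Let $D_4$ be the part of $M_4+\frac12[S_2,M^++M^-]$ that contains no Fock operator after normal ordering.

Every monomial of $L_1$ either has $\mathsf m1=0$ or contains an annihilator of the band mode. A normally ordered product inherits this property from its right factor, and division by frequencies preserves it. Hence $D_21=D_41=0$, and $\Omega$ is the identity on $\mathcal I$.

Split the dot operators into five subspaces: $\mathbb C1$, the spin operators $\mathfrak s=\{d^\dagger xd:\operatorname{tr}x=0\}$, $\mathbb Cn_0$, the span of the $d_a$, and the span of the $d_a^\dagger$. Choose a $U(N)$-invariant inner product that makes them orthogonal, and let $P_c$ project on the last three. The Appendix shows that, up to negligible terms and with $m$ real and bounded,

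$$
\begin{gathered}
D_2\mathfrak s=0,\qquad D_2n_0=-iNn_0,\qquad
D_2d_a=\big[(N-1)m-\tfrac{iN}2\big]d_a,\qquad
D_2d_a^\dagger=\big[-(N-1)m-\tfrac{iN}2\big]d_a^\dagger,\\
\lambda^4D_4=-i\gamma+\tilde O(\lambda^4\gamma)\quad\text{on }\mathfrak s.
\end{gathered} \tag{12}
$$

Using these values for $D_2$, define the normal operator $L_*$ and its damping $K$:

$$
L_*=L_0+\lambda^2D_2+\lambda^4L_4-i\gamma(1-P_c),\qquad K=-\operatorname{Im}L_*. \tag{13}
$$

Then $K\ge\gamma+\sum_{\rm legs}\nu$ and $K\ge\lambda^2P_c$. We write $\|u\|_\pm=\|K^{\pm1/2}u\|$, and similarly for functionals. Let $\Pi$ be the orthogonal projection on $\mathcal I$.

**Lemma.** *Write $\Omega L\Omega^{-1}-i\gamma\Pi=L_*+E$. Then*

$$
\|K^{-1/2}EK^{-1/2}\|\le\eta,\qquad \eta=\tilde O(\lambda\kappa^2)\ll1. \tag{14}
$$

*Proof.* If $|\xi|\le v$, then

$$
\|\mathsf a(\xi)K^{-1/2}\|\le C\sqrt\ell. \tag{15}
$$

For the part of $\xi$ with $\nu\ge\gamma$, this follows from (9) and the Schwarz inequality $\|\mathsf a(\xi)u\|\le\|\xi/\sqrt\nu\|\,\|(\sum\nu)^{1/2}u\|$. For the part with $\nu<\gamma$, it follows from $\|\mathsf a(\xi)\|\le C\sqrt\gamma$.

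We now bound each contribution to the left side of (14).

- The term $\lambda^2M^0$ contributes $O(\lambda^2\ell)$, by (15) on both sides.
- Apart from $D_4$, each monomial of $M_3$, $M_4$ and $[S_2,M^0+\frac12M^++\frac12M^-]$ retains a Fock operator with $|\xi|\le v$. Move it to the far left if it is a creator and to the far right otherwise. Use (15) on that side and $K\ge\gamma$ on the other. The total is $\tilde O(\lambda^3/\sqrt\gamma)=\tilde O(\lambda\kappa)$.
- Each term of $\lambda^4[S_2,D_2]$ and $\lambda^4D_4P_c$ has $P_c$ on one side. It contributes $\tilde O(\lambda^4/\lambda\sqrt\gamma)=\tilde O(\lambda\kappa)$.
- On $\mathfrak s$, the term $\lambda^4D_4+i\gamma$ contributes $\tilde O(\lambda^4)$.
- On the dot factor $1$, the term $i\gamma(1-\Pi)$ acts only when a band leg is present. It contributes at most $\gamma/W$.
- The remainder in (11) and the negligible terms contribute $\tilde O(\lambda^5/\gamma)=\tilde O(\lambda\kappa^2)$. ∎

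For $y(t)=ye^{-it(L_*+E)}$, the lemma gives the dissipation inequality

$$
\frac d{dt}\|y\|^2\le-2(1-\eta)\|y\|_+^2\le-2(1-\eta)\gamma\|y\|^2. \tag{16}
$$

For real $\omega$, let $R_*=(\omega-L_*)^{-1}$ and $R'=(\omega-L_*-E)^{-1}$. Normality of $L_*$ and a Neumann series give

$$
\|K^{1/2}R_*K^{1/2}\|\le1,\qquad \|K^{1/2}(R'-R_*)K^{1/2}\|\le2\eta. \tag{17}
$$

A functional $y$ that vanishes on $\mathcal I$ continues to do so under the evolution, so it does not feel the added term $\Pi$. For such $y$,

$$
ye^{-itL}=y\Omega^{-1}e^{-it(L_*+E)}\Omega,\qquad
yR(\omega)\equiv-i\int_0^\infty dt\,e^{i\omega t}ye^{-itL}=y\Omega^{-1}R'\Omega. \tag{18}
$$

On these functionals $R(\omega)$ inverts $\omega-L$.

The functional $\varphi_{\rm in}L$ is bounded and vanishes on $\mathcal I$, as does the difference of any two initial functionals. By (16) and (18), the limit $\varphi=\lim_{t\to\infty}\varphi_{\rm in}e^{-itL}$ exists and is independent of the initial dot state. It satisfies $\varphi L=0$ and agrees with $\varphi_{\rm in}$ on $\mathcal I$. By (8), the steady-state Green function is $G^r_\sigma(\omega)=\varphi QR(\omega)d_\sigma$.

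### C. Estimates for the Green Function

From here on $\omega\in I=[\frac34,\frac74]$, an interval that contains both chemical potentials.

#### 1. Approximate Solutions

For $Z=\zeta_0n_0+d^\dagger\zeta d$, let $\varphi_0(Z)=\operatorname{tr}\zeta/N$. Let $\varphi_0$ vanish on odd dot operators and on vectors with legs. With $w_{-1}=0$, define

$$
\varphi_nL_0=-\varphi_{n-1}L_1\quad(n=1,2,3),\qquad
w_n(\omega-L_0)=\varphi_nQ+w_{n-1}L_1\quad(n=0,1,2). \tag{19}
$$

The first equation is imposed on vectors with legs. The functionals $\varphi_n$ and $w_n$ have $n,n-2,\dots$ legs. The legless part of $\varphi_1L_1$ is $\varphi_0D_2$, which is negligible.

We take the legless part of $\varphi_2$ to be $\beta(\zeta_0-\operatorname{tr}\zeta/N)$. By (12), a unique bounded $\beta$ gives $\varphi_3L_1n_0=0$, and conjugation symmetry makes it real. Since $\varphi_3L_1$ is $U(N)$-invariant and vanishes on $1$, its whole legless part is then zero.

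All the $\varphi_n$, $w_n$ and $\partial_\omega w_n$ are regular. Indeed, a denominator that involves a band leg has modulus at least $W$. With only Matsubara legs, charge conservation and (3) leave real parts of modulus at least $\frac14$, with two exceptions. These are $z_k-\bar z_q$ in $\varphi_2$ and $\omega-z_k$ in $w_1$. Both cancel against their numerators, as (A5) and (A6) show.

Put $\varphi_{\rm ap}=\sum_{n\le3}\lambda^n\varphi_n$, $w=\sum_{n\le2}\lambda^nw_n$ and $\delta\varphi=\varphi-\varphi_{\rm ap}$. Up to a negligible term, the residuals are

$$
\begin{aligned}
s&\equiv\varphi_{\rm ap}L=\lambda^4s_4+(\lambda^5\varphi_1+\lambda^6\varphi_2+\lambda^7\varphi_3)L_4, & s_4&=\varphi_3L_1,\\
l&\equiv\varphi_{\rm ap}Q-w(\omega-L)=\lambda^3l_3+\lambda^4wL_4, & l_3&=\varphi_3Q+w_2L_1.
\end{aligned} \tag{20}
$$

The functionals $s,l,w,\delta\varphi$ vanish on $\mathcal I$, and $\delta\varphi=sR(0)$.

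Let $A=L_1d_\sigma=\sum_bY_{\sigma b}c_b$, $B=[Q,L_1]$ and $\omega'=\omega-\epsilon_\sigma$. From $Ld_\sigma=\epsilon_\sigma d_\sigma+\lambda A$, $[Q,L]=\epsilon_\sigma Q+\lambda B$ and $\varphi L=0$ we get

$$
G^r_\sigma=\frac{\varphi Qd_\sigma}{\omega'}+\frac{\lambda\varphi QA}{\omega'^2}+\frac F{\omega'^2},\qquad F=\lambda^2\varphi BRA. \tag{21}
$$

The first numerator is real. So is the second, since it differs from its conjugate by $\varphi LY_{\sigma\sigma}=0$. The density of states is thus $\rho_\sigma=-\operatorname{Im}F/\pi\omega'^2$. The same commutator identity, applied to $\varphi_{\rm ap}$, gives

$$
F=\lambda(\omega'w-\varphi_{\rm ap}Q)A+\lambda\,yRA,\qquad y=\omega'l-sQ+\lambda\,\delta\varphi B. \tag{22}
$$

By (A7), the first term is $\Gamma\Delta(\omega)-\Gamma^2\varphi_3QA+O(\Gamma^3)$. Here $\Delta=W/[2(\omega+iW)]$, so that $\operatorname{Im}\Delta=-\Lambda(\omega)/2$.

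#### 2. Error Bounds

Expand $\Omega=1+\lambda S_1+\lambda^2(\frac12S_1^2+S_2)+\tilde O(\lambda^3)$, and likewise $\Omega^{-1}$. In the norm $\|\cdot\|_-$ the resulting terms have the following sizes.

- A regular term with at least one leg is $\tilde O(1)$, by (9).
- A bounded legless term in the range of $P_c$ is $O(1/\lambda)$.
- Any bounded term is $O(\kappa/\lambda^2)$.

When $S_2$ acts on a regular term with legs, it either removes two legs or adds two. In the first case the result is regular, by (9). In the second an original leg remains, so the $\|\cdot\|_-$ norm is again $\tilde O(1)$.

Let $\tilde O_-$ denote a bound in this norm. Then

$$
\begin{aligned}
\Omega A&=A+\lambda u^{(0)}+\tilde O_-(\lambda\kappa),\\
(\omega'l-sQ)\Omega^{-1}&=\lambda^3\omega l_3+\lambda^4y^{(0)}+\tilde O_-(\lambda^4\kappa),\\
s\Omega^{-1}&=\lambda^4s_4+\tilde O_-(\lambda^5\kappa),
\end{aligned} \tag{23}
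$$

where $u^{(0)}$ and $y^{(0)}$ are bounded and legless. In the first two lines, charge conservation confines every legless term to the span of the $d_a$.

In the third line, the only legless terms below order $\lambda^7$ occur at order $\lambda^6$. They vanish on $1$, and we must check them on $\mathfrak s$. Those generated from $s_4$ vanish there by $U(N)$ invariance. The functional $\varphi_2L_4$ has no legless part. Finally, $\varphi_1L_4S_1$ is negligible on $\mathfrak s$, by (A8).

It remains to bound $\delta\varphi B$. Equations (17) and (23) give

$$
\delta\varphi\,\Omega^{-1}=y_1+y_2,\qquad y_1=\lambda^4s_4R_*(0),\qquad \|y_2\|_+=\tilde O(\lambda^5\kappa^2).
$$

The functional $y_1$ has two or four legs and a kernel bounded by $C\lambda^4\prod v/(\gamma+\sum\nu)$. Hence $\|y_1\|=\tilde O(\lambda^4)$, by (9). In particular $\varphi=\varphi_0+O(\lambda)$.

The operator $B$ is regular and linear in Fock operators. When it adds a leg to $y_1$, (15) applies. When it removes one, (9) leaves a kernel bounded by $C\ell\lambda^4\prod v$ with at least one leg. Thus $\|y_1B\|_-=\tilde O(\lambda^4)$. Since $B'=\Omega B\Omega^{-1}=B+O(\lambda)$, it follows that $\|y_1B'\|_-=\tilde O(\lambda^3\kappa)$.

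For $y_2$, write $B'=B+\lambda[S_1,B]+\tilde O(\lambda^2)$. The part of $[S_1,B]$ without Fock operators changes the charge of the dot factor, so each of its terms has $P_c$ on one side. The estimates in the lemma then give $\|K^{-1/2}B'K^{-1/2}\|=\tilde O(\kappa^2/\lambda^2)$. Altogether,

$$
\lambda\,\delta\varphi B\,\Omega^{-1}=\tilde O_-(\lambda^4\kappa^4). \tag{24}
$$

Now insert (23) and (24) in $yRA=(y\Omega^{-1})R'(\Omega A)$. The outer factors have $\|\cdot\|_-$ norms $\tilde O(\lambda^3)$ and $\tilde O(1)$. By (17), replacing $R'$ by $R_*$ costs $\tilde O(\lambda^3\eta)$. The operator $R_*$ conserves the number of legs, and it is bounded on the legless $d_a$ because $\omega\ge\frac34$. The legless terms therefore contribute $O(\lambda^5)$. We conclude that

$$
F=\Gamma\Delta(\omega)+\Gamma^2\big(\omega\,l_3R_*A-\varphi_3QA\big)+\tilde O(\Gamma^{5/2}/\theta^2). \tag{25}
$$

### D. Results

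#### 1. Relaxation

**Theorem 1.** *Assume (3). The steady-state dot density matrix and retarded Green function exist and do not depend on the initial dot state. There is an $\eta=\tilde O(\Gamma^{1/2}/\theta)$ such that both $|G^r_\sigma(t)|$ and the distance of the dot density matrix from its limit are at most $Ce^{-(1-\eta)\gamma t}$. The rate $\gamma$ is asymptotically exact: for every spin operator $X\in\mathfrak s$ of unit norm, uniformly in $t\ge0$,*

$$
\langle X(t)\rangle=e^{-\gamma t}\,\langle e^{iH_dt}Xe^{-iH_dt}\rangle_{\rm in}+\tilde O(\Gamma^{1/2}/\theta). \tag{26}
$$

*Proof.* Existence and independence of the initial state were shown in Sec. II B. For the decay bounds, apply (16) and (18) to $\varphi_{\rm in}-\varphi$ and $\varphi Q$, using $\varphi=\varphi_0+O(\lambda)$.

Integrating (16) gives $\int_0^\infty\|y(t)\|_+^2dt\le\|y\|^2$, and the same bound holds for vectors evolving under $L_*$. Duhamel's formula, (14) and the Schwarz inequality then give $\|e^{-it(L_*+E)}-e^{-itL_*}\|\le\eta$ for all $t$. Equation (26) follows from $\Omega=1+O(\lambda)$ and $\varphi_0X=0$. ∎

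In particular, $\rho_\sigma$ is analytic in the strip $|\operatorname{Im}\omega|<(1-\eta)\gamma$, even when both Fermi edges are sharp.

#### 2. Density of States

With $\Psi$ the digamma function, define

$$
\Phi(\epsilon)=-\ln2\pi T-\operatorname{Re}\Psi\Big(\frac12+\frac{\gamma-i\epsilon}{2\pi T}\Big),\qquad
\mathcal A_\alpha=\frac{\Gamma(\mu_\alpha)\Gamma_\alpha(\mu_\alpha)}{2\pi^2\mu_\alpha^3}. \tag{27}
$$

At $T=0$ this means $\Phi(\epsilon)=-\ln|\epsilon+i\gamma|$.

**Theorem 2.** *Assume (3). Uniformly for $\omega\in I$,*

$$
\rho_\sigma(\omega)=\frac{\Gamma(\omega)}{2\pi\omega^2}
+\sum_\alpha\mathcal A_\alpha\sum_{b=1}^N\Big(1-\frac{\delta_{b\sigma}}N\Big)\Phi(\omega-\mu_\alpha-\epsilon_\sigma+\epsilon_b)
+\Gamma^2r_\sigma(\omega)+\tilde O\Big(\frac{\Gamma^{5/2}}{\theta^2}\Big), \tag{28}
$$

*where $|r_\sigma|\le C$ and $|\partial_\omega r_\sigma|\le C\ell$. The last term is $o(\Gamma^2)$.*

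*Proof.* We evaluate $\omega l_3R_*A$ in (25). Call a function of $\omega$ a *background* if it obeys the bounds stated for $r_\sigma$. The constant $\varphi_3QA$ and the contribution of the band leg are backgrounds.

For a Matsubara leg, the Appendix shows that $l_3(Zc_{kb})=v_kg_k\,\Xi_b(Z;\omega,z_k)$. The function $\Xi_b$ and its first derivatives are bounded, $\Xi_b(1)=0$, and up to negligible terms

$$
\Xi_b(d^\dagger xd;\mu_\alpha,\mu_\alpha)=\frac{i\Lambda(\mu_\alpha)}{\mu_\alpha^2}\Big(x_{b\sigma}-\frac{\delta_{b\sigma}}N\operatorname{tr}x\Big). \tag{29}
$$

Decompose $Y_{\sigma b}=X_b+\delta_{b\sigma}[\frac1N+(1-\frac1N)n_0]$, with $X_b=d_b^\dagger d_\sigma-\delta_{b\sigma}(1-n_0)/N\in\mathfrak s$. For each lead, $Z=X_b$ and $Z=n_0$ produce sums of the form

$$
T\sum_\nu\frac{\mathcal N(\omega,\nu)}{i(\nu+\chi)},\qquad \mathcal N=\omega v_k^2g_k\Xi_b(Z;\omega,z_k),\qquad \chi=\gamma'-i(\omega-\omega_0).
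$$

For $X_b$ we have $\gamma'=\gamma$ and $\omega_0=\mu_\alpha+\epsilon_\sigma-\epsilon_b$. For $n_0$ we have $\gamma'=N\Gamma$ and $\omega_0=\mu_\alpha$.

Subtract $\mathcal N_0(1-\chi)/(1+\nu)$ from the numerator, where $\mathcal N_0=\mathcal N(\omega_0,0)$. The difference is at most $C\min(|\nu+\chi|,v_k)$ and its $\omega$ derivative is at most $Cv_k$. It therefore sums to a background. The subtracted part sums to

$$
\frac{\mathcal N_0}{2\pi i}\Big[\Psi\Big(\frac12+\frac1{2\pi T}\Big)-\Psi\Big(\frac12+\frac\chi{2\pi T}\Big)\Big].
$$

For $Z=n_0$, Eq. (29) with $x=1$ shows that $\mathcal N_0$ is negligible. For $Z=X_b$, it gives

$$
\mathcal N_0=p_\alpha\Lambda(\mu_\alpha)^2(1-\delta_{b\sigma}/N)/\mu_\alpha+O(\Gamma^2).
$$

Insert these values in $\rho_\sigma=-\operatorname{Im}F/\pi\omega'^2$. Replacing $\omega'^{-2}$ by $\mu_\alpha^{-2}$ in front of $\Phi$ changes only the background and the error term. This is (28). ∎

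Take $V>0$ fixed, $T=0$ and degenerate levels. On the scale $\gamma$, everything in (28) except one logarithm varies by $o(\Gamma^2)$. Uniformly for bounded $\tilde\omega$,

$$
\lim_{\Gamma\to0}\frac{\rho_\sigma(\mu_\alpha+\gamma\tilde\omega)-\rho_\sigma(\mu_\alpha)}{(N-1/N)\,\mathcal A_\alpha}=-\frac12\ln(1+\tilde\omega^2). \tag{30}
$$

**The exact density of states therefore has a local maximum within $o(\gamma)$ of each chemical potential.** Its height above the first term of (28) is $(N-1/N)\mathcal A_\alpha\ln(1/\gamma)+O(\Gamma^2)$. At nonzero temperature $\Phi(0)=-\ln\max(T,\gamma)+O(1)$, so the growth of the peaks on cooling stops at $T\sim\gamma$.

## III. DISCUSSION

### A. Theoretical Results

For $T=0$ and a band that is flat across the bias window, Eq. (4) becomes $\gamma=N\Gamma_L\Gamma_RV/(2\pi\mu_L\mu_R)$. This is the golden-rule estimate of Wingreen and Meir. Theorems 1 and 2 show that it is, to leading order and with coefficient one, both the spin relaxation rate and the width of the peaks. The bounds include $T=0$, so no strong-coupling regime of the kind proposed in Ref. [3] appears on cooling within the range (3).

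The weight $N-1/N$ passes two checks. It vanishes for a noninteracting level, $N=1$, where the non-crossing approximation fails. For $N=2$, the logarithm in (28) has relative coefficient $3\Gamma/2\pi\mu$. This is Kondo's coefficient $2\Gamma/\pi\mu$ [17], multiplied by the exchange fraction $3/4$ of the cotunneling cross section.

The theorems have definite limits. They are asymptotic in $\Gamma$, and the constants have not been estimated numerically. The background $r_\sigma$ is bounded but not evaluated. The condition $V+T\ge\Gamma^{1/5}$ is much stronger than the expected condition $V+T\gg T_K$, and under it the peaks are a relative correction of order $\Gamma\ln(1/\Gamma)$. The crossover to the unitary limit, including the parameters plotted in Ref. [1], is not covered.

### B. Relation to Experiment

The current is $J=\sum_\sigma\int d\omega\,(f_L-f_R)\,p_Lp_R\Gamma(\omega)\rho_\sigma(\omega)$ [1,18]. For $V>0$, the weight $(f_L-f_R)/V$ is a probability density bounded by $C/\theta$, with exponential tails on the scale $\theta$ and negligible weight outside $I$. The average of each $\Phi$ in (28) is therefore $\ln(1/\theta)+O(1)$, and

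$$
J=J_{\rm cot}\Big[1+\Big(N-\frac1N\Big)\frac{\Gamma(\mu_R)}{\pi}\ln\frac1{V+T}+O(\Gamma)\Big],\qquad
J_{\rm cot}=Np_Lp_R\int_I\frac{d\omega}{2\pi}(f_L-f_R)\frac{\Gamma(\omega)^2}{\omega^2}.
$$

This supplies a remainder bound for the logarithmic zero-bias anomaly known from perturbation theory [19,20]. At this order the current is cut off by $V+T$ and does not reveal $\gamma$. Measuring the line shape (30) calls for a weakly coupled third terminal [21].

Theorem 2 also covers Zeeman splittings of any fixed multiple of $\gamma$, a case that Ref. [1] placed outside the reach of its method. For $N=2$, each spin shows a shifted peak of weight $1$ and an unshifted peak of weight $\frac12$ near each chemical potential. The unshifted peaks of the non-crossing approximation were regarded in Ref. [1] as spurious. When the bias keeps the dot unpolarized, as it does here, the exact model has an unshifted peak too, in line with Appelbaum's perturbative theory [19].

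## IV. CONCLUSION

For the weakly coupled infinite-$U$ Anderson model at finite bias, we have proved exponential relaxation and obtained the positions, widths, shapes and weights of the split Kondo peaks. All error bounds are uniform down to zero temperature. They follow from the estimate (14), which shows that current-induced spin relaxation controls arbitrarily many low-energy lead excitations. Extending that estimate to biases near the Kondo temperature would require a running coupling and remains open.

## APPENDIX: LOW-ORDER COEFFICIENTS

Let $X=d^\dagger xd$ and $Z=\zeta_0n_0+d^\dagger\zeta d$. The rules (6) give

$$
\begin{aligned}
L_1X&=d^\dagger xc-\bar cxd,\qquad L_1d_a=(Yc)_a,\\
L_1(d^\dagger xc_k)&=-\bar c\,Yx\,c_k+v_k(g_kX-f_kn_0\operatorname{tr}x),\\
L_1(Zc_{kb})&=v_k[g_k\zeta_0d_b+f_k(\zeta d)_b]+\text{(two legs)},\\
L_1(Z\bar c_{qa}c_{kb})&=v_k\bar c_{qa}[g_k\zeta_0d_b+f_k(\zeta d)_b]-v_q[\bar g_q\zeta_0d_a^\dagger+\bar f_q(d^\dagger\zeta)_a]c_{kb}+\text{(three legs)}.
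\end{aligned} \tag{A1}
$$

The other rules we need follow by conjugation. For $n=1,2$ put

$$
m_n=\sum_j\frac{v_j^2g_j}{z_j^n}=\int\frac{d\epsilon}{2\pi}\frac{\Lambda(1-f)}{\epsilon^n}. \tag{A2}
$$

For $T>0$ the contour passes below $0$ on a semicircle of radius $T$. The part with $\operatorname{Re}\epsilon<\frac12$ is negligible, and it is absent at $T=0$. Hence $\operatorname{Im}m_n$ is negligible. We set $m=\operatorname{Re}m_1$ and note that $\sum_jv_j^2f_j/z_j=i/2-m_1$.

### 1. The Rates

Let angular brackets denote the legless block of an operator. Then $D_2=-\langle L_1L_0^{-1}L_1\rangle$, and (A1) gives

$$
D_2X=-2i(\operatorname{Im}m_1)X+i(1-2\operatorname{Im}m_1)\,n_0\operatorname{tr}x,\qquad
D_2d_a=\big[(N-1)m_1-\tfrac{iN}2\big]d_a .
$$

Together with $D_21=0$ and conjugation, this proves the first line of (12).

Next, $D_4=\langle M_4\rangle-\langle M^-(L_0-i\gamma)^{-1}M^+\rangle$. By (9), setting $\gamma=0$ here changes $D_4$ by $\tilde O(\gamma)$. To evaluate the result on $\mathfrak s$, temporarily delete the modes with $\nu<\nu_{\min}$. In the sector of the adjoint representation, $0$ is then an isolated eigenvalue of $L_0$ with irreducible eigenspace $\mathfrak s$. The perturbed eigenvalue is the same for $L_0+\lambda L_1$ as for its conjugate by $e^{\lambda S_1}$. Comparing fourth-order coefficients gives, on $\mathfrak s$,

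$$
D_4|_{\gamma=0}=\Sigma_4-D_2\langle L_1L_0^{-2}L_1\rangle,\qquad \Sigma_4=-\langle L_1(L_0^{-1}L_1)^3\rangle,
$$

where $L_0^{-1}$ is taken to be zero on legless vectors. All sums converge absolutely, so we may let $\nu_{\min}\to0$. The term containing $D_2$ is negligible.

For $\operatorname{tr}x=0$, the first two steps in $\Sigma_4X$ produce

$$
\sum_{k,q}\frac{v_kv_q}{\bar z_q-z_k}\;\bar c_q\Big(\frac{Yx}{z_k}-\frac{xY}{\bar z_q}\Big)c_k .
$$

Let $\zeta_0,\zeta$ refer to the $(a,b)$ entry of the bracket. Summing over all spin indices,

$$
\zeta_0\,d_a^\dagger d_b\to\Big(\frac1{z_k}-\frac1{\bar z_q}\Big)X,\qquad
d_a^\dagger(\zeta d)_b\to-\frac{NX}{\bar z_q},\qquad
(d^\dagger\zeta)_ad_b\to\frac{NX}{z_k}.
$$

The last two steps therefore give

$$
\Sigma_4=\sum_{k,q}\frac{v_k^2v_q^2}{\bar z_q-z_k}\Big[g_k\bar g_q\Big(\frac1{z_k}-\frac1{\bar z_q}\Big)^2+\frac{Ng_k\bar f_q}{z_k^2}+\frac{N\bar g_qf_k}{\bar z_q^2}\Big]. \tag{A3}
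$$

The first term equals $m_2\bar m_1-m_1\bar m_2$ and is negligible. The other two equal

$$
2i\operatorname{Im}\Big[N\int\frac{d\epsilon}{2\pi}\frac{\Lambda(1-f)}{\epsilon^2}\int\frac{d\epsilon'}{2\pi}\frac{\Lambda(\epsilon')f(\epsilon')}{\epsilon'-\epsilon+i0}\Big],
$$

with the outer contour as in (A2). For real $\epsilon$ the inner integral has imaginary part $-\Lambda f/2$. Hence $\Sigma_4=-i\gamma/\Gamma^2$ up to negligible terms, which completes (12).

### 2. The Approximate Solutions

Equations (19) and (A1) give

$$
\varphi_1(d^\dagger xc_k)=-\frac{v_kg_k\operatorname{tr}x}{Nz_k},\qquad
\varphi_1(\bar c_qxd)=-\frac{v_q\bar g_q\operatorname{tr}x}{N\bar z_q},\qquad
w_0(d_b)=\frac{\delta_{b\sigma}}{N\omega}. \tag{A4}
$$

For two Matsubara legs, the numerator of $\varphi_2$ contains the factor $1/\bar z_q-1/z_k$. It cancels the small denominator and leaves

$$
\varphi_2(Z\bar c_{qa}c_{kb})=\frac{v_kv_qg_k\bar g_q}{Nz_k\bar z_q}(\zeta_0\delta_{ab}-\zeta_{ba}). \tag{A5}
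$$

In $w_1$ the corresponding factor is $1/\omega-1/z_k$. For any mode $k$,

$$
w_1(Zc_{kb})=\frac{v_k}{N\omega}\Big[\frac{g_k(\zeta_{b\sigma}-\zeta_0\delta_{b\sigma})}{z_k}+\frac{(f_k+g_k)\zeta_{b\sigma}}{\omega-z_k}\Big], \tag{A6}
$$

and the last term is present only for the band mode. It follows that

$$
\begin{gathered}
\varphi_1QA=\Big(1-\frac1N\Big)m_1,\qquad \omega w_1A=\Big(1-\frac1N\Big)m_1+\Delta,\\
w_2(d_b)=\delta_{b\sigma}G_1,\qquad G_1=\Big(1-\frac1N\Big)\Big(\frac\beta\omega+\frac{m_1}{\omega^2}\Big)+\frac\Delta{\omega^2}.
\end{gathered} \tag{A7}
$$

Finally, $S_1X=\sum_kv_k(d^\dagger xc_k/z_k+\bar c_kxd/\bar z_k)$. By (A4),

$$
\varphi_1L_4S_1X=\frac{2i\operatorname{Im}m_2}{N\Gamma^2}\sum_a\epsilon_ax_{aa}, \tag{A8}
$$

which is negligible.

### 3. The Weight of the Peak

Fix a Matsubara leg $c_{kb}$ and write $z=z_k$. For a functional $y$, define $\hat y(u)=y(uc_{kb})/v_kg_k$, and let $\bar Qu=[u,d_b\}$. Since $f_k=-g_k$,

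$$
L_1(uc_{kb})=(L_1u)c_{kb}+v_kg_k\bar Qu .
$$

The recursions (19) and the definition of $l_3$ become

$$
\begin{aligned}
\hat\varphi_{n+1}(-z-L_0)&=\varphi_n\bar Q+\hat\varphi_nL_1,\\
\hat w_2(\omega-z-L_0)&=\hat\varphi_2Q+w_1\bar Q+\hat w_1L_1,\\
\Xi_b\equiv\hat l_3&=\hat\varphi_3Q+w_2\bar Q+\hat w_2L_1,
\end{aligned} \tag{A9}
$$

with $\hat w_1(Z)=(\zeta_{b\sigma}-\zeta_0\delta_{b\sigma})/N\omega z$. After the cancellations (A5) and (A6), every denominator stays away from zero for $\omega\in I$ and $z\in\mu_\alpha-i[0,\infty)$. Hence $\Xi_b$ and its first derivatives are bounded there. Also $\Xi_b(1)=0$.

Now put $z=\omega=\mu_\alpha$. The first line of (A9) is the conjugate of the recursion for $w_n$. For odd $u$ it therefore gives $\hat\varphi_{n+1}(u^\dagger)=-\overline{w_n(u)}$, with $\sigma$ replaced by $b$ in $w_n$. Since $QX=-(d^\dagger x)_\sigma$ and $\bar QX=-(xd)_b$, we obtain, up to negligible terms,

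$$
(\hat\varphi_3Q+w_2\bar Q)X=x_{b\sigma}(\bar G_1-G_1)=\frac{i\Lambda(\omega)}{\omega^2}x_{b\sigma}. \tag{A10}
$$

For the remaining term, put $\tau=\delta_{b\sigma}\operatorname{tr}x$. We have $Q(d^\dagger xc_q)=0$ and $\bar Q(d^\dagger xc_q)=-(Yxc_q)_b$. The second line of (A9) then reads

$$
-z_q\,\hat w_2(d^\dagger xc_q)=\frac{v_q}{N\omega}\Big[g_q(x_{b\sigma}-\tau)\Big(\frac1{z_q}+\frac1\omega\Big)+(f_q+g_q)\,\tau\Big(\frac1\omega-\frac1{\omega-z_q}\Big)\Big].
$$

Multiplying by $-v_q/z_q$ and summing over $q$,

$$
\hat w_2(d^\dagger xc)=\frac1{N\omega}\Big[(\tau-x_{b\sigma})\Big(m_2+\frac{m_1}\omega\Big)+\frac{\tau\Delta}\omega\Big].
$$

For $\bar c_qxd$ we have instead $\bar Q(\bar c_qxd)=0$ and $Q(\bar c_qxd)=-(\bar c_qxY)_\sigma$. The same steps show that $\hat w_2(\bar cxd)$ is given by the same expression with $m_1$, $m_2$ and $\Delta$ conjugated. Up to negligible terms,

$$
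\hat w_2L_1X=\frac{2i\tau\operatorname{Im}\Delta}{N\omega^2}=-\frac{i\Lambda(\omega)}{\omega^2}\frac\tau N. \tag{A11}
$$

The sum of (A10) and (A11) is Eq. (29).
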